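\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\sfp}{\mathsf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Polarization tomography and momentum ray transforms]{Global uniqueness in polarization tomography and for momentum ray transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Polarization tomography asks for a matrix field $f$ on a Riemannian manifold, given the propagators of the equation $D\eta/dt=\pi_{\dot\gamma}f\eta$ along the geodesics that join boundary points. We prove global uniqueness for this nonlinear problem on every smooth simple manifold of dimension $n\ge3$, together with a Lipschitz stability estimate. For $n=3$ the skew-symmetric part of $f$, which is known not to be determined, is assumed given. No smallness, curvature or genericity assumption is made. The result follows from an algebraic criterion for the injectivity of ray transforms on whole tensor fields. The criterion also covers momentum ray transforms with a direction dependent attenuation.
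\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n$, and let $\gamma:[0,\ell]\to M$ run over the unit speed geodesics with both ends on $\pa M$. The {\it momentum ray transforms} of a symmetric tensor field $f$ of rank $m$ are
$$
(I^jf)(\gamma)=\int_0^\ell t^j\la f(\gamma(t)),\dot\gamma(t)^m\ra\,dt\qquad(j=0,1,\dots).
$$
The ordinary ray transform $I^0$ vanishes on potential fields, so more data are needed to see the whole of $f$. In Euclidean space, Krishnan, Manna, Sahoo and Sharafutdinov \cite{KMSS} reconstruct $f$ from $I^0f,\dots,I^mf$. Uniqueness is also known on real-analytic simple manifolds \cite{AM} and on simple surfaces \cite{KMM}.

Optics supplies another way to see a whole tensor field, and it leads to a nonlinear problem. Let $f$ be a smooth field of endomorphisms of $TM\otimes\C$, and let $\pi_v$ be the orthogonal projection onto $v^\perp$. In a weakly anisotropic medium the polarization $\eta(t)\perp\dot\gamma(t)$ obeys Rytov's law \cite[Chapter 5]{Sh}
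\begin{equation}\label{1.1}
\frac{D\eta}{dt}=\pi_{\dot\gamma}f\eta .
\end{equation}
Write $\Phi_f(\gamma)$ for the map $\eta(0)\mapsto\eta(\ell)$. The problem of {\it polarization tomography}, posed in this form by Novikov and Sharafutdinov \cite{NS}, is to recover $f$ from $\Phi_f$. In integrated photoelasticity $n=3$, the field is symmetric, and $\Phi_f(\gamma)$ is measured only up to a scalar factor.

The linearization at $f=0$ is treated in \cite{Sh,LS}. For the nonlinear problem, \cite{NS} proves uniqueness for $C^1$-small fields under a curvature bound, and gives a partial global result in $\R^3$. It also finds an obstruction for $n=3$: the field $f\eta=\nabla\lambda\times\eta$ with compactly supported $\lambda$ has the same data as $f=0$. Novikov \cite{No2} reconstructs small fields by iteration, and Holman \cite{Ho} proves local uniqueness near generic $(g,f)$. The results of Paternain, Salo, Uhlmann and Zhou \cite{PSUZ} on this problem need $n\ge5$ and a strictly convex function. A simple manifold need not have such a function \cite{Am,La}. To our knowledge, global uniqueness was open even for symmetric fields in a ball of $\R^3$.

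We prove the following for $n\ge3$.

(1) On every smooth simple manifold, $\Phi_f$ determines $f$ if $n\ge4$, and determines $f$ among fields with a given skew-symmetric part if $n=3$. In the latter case, $\Phi_f$ up to scalar factors determines the trace-free part of $f$ (Theorem \ref{T:pol}). This is the main result.

(2) The dependence of $f$ on $\Phi_f$ is Lipschitz (Corollary \ref{C:stab}).

(3) A ray transform defined by an ordinary differential equation with coefficients polynomial in $\dot\gamma$ is injective as soon as a pointwise algebraic condition holds (Theorem \ref{T:crit}). This implies (1), and it applies to attenuated momentum ray transforms (Corollary \ref{C:mom}).

Statements (1) and (3) also hold on manifolds with a strictly convex function. The metric is always assumed known; the method does not settle boundary rigidity for two smooth metrics. For $n=3$ we do not describe the ambiguity in an unknown skew-symmetric part.

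Ray transforms with general smooth weights can have a kernel \cite{Bo}, so the dependence on the direction has to be used. We continue the solution of the transport equation to complex directions. This idea is familiar in Euclidean space \cite{No1} and on surfaces \cite{BP}, where a complex direction turns the transport equation into a $\bar\pa$-equation on a plane or on the surface itself. A general manifold has no totally geodesic surfaces. We use instead the pseudoconcavity of the resulting CR structure, in the spirit of \cite{HN}, with the weighted FBI technique of \cite{Sj,Ma} applied in a part of the variables, as in \cite{Ta}. Our algebraic condition is modelled on the complex ellipticity condition of \cite{Sm}.

Section 2 fixes notation and contains a geometric lemma. Section 3 states the criterion and derives its consequences. The criterion is proved in Sections 4--7.

\section{Preliminaries}

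\subsection{Admissible manifolds}

A compact connected manifold with strictly convex boundary is {\it simple} if it has no trapped geodesics and no conjugate points. We call $(M,g)$ {\it admissible} if it is smooth, compact and connected, $n\ge3$, the boundary is strictly convex, and either $M$ is simple or it carries a smooth strictly convex function. Then $M$ lies in the interior of a manifold $M_1$ of the same kind, in which geodesics that leave $M$ do not return; see \cite{PSU}. We trivialize $TM$ by an orthonormal frame.

Let $G$ be the geodesic vector field on the unit sphere bundle $SM$. A matrix function on $SM$ is {\it polynomial} if its entries are polynomials in $v$ with coefficients smooth in $x$.

\subsection{Complex directions}

Extend $g$ complex bilinearly and put
$$
Q_x=\{v\in T_xM\otimes\C\mid g(v,v)=1\}.
$$
Take coordinates $x=(s,z)\in\R\times\R^d$, where $d=n-1$. A vector $v\in Q_x$ with $\la ds,v\ra\ne0$ has the form $v=w^{-1}(1,\zeta)$. Here $\zeta\in\C^d$ is the {\it slope}, and $w\ne0$ is a square root of $g((1,\zeta),(1,\zeta))$. In the local coordinates $(x,\zeta)$,
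$$
G=w^{-1}X,\qquad X=\pa_s+\zeta\cdot\pa_z+\Gamma(x,\zeta)\cdot\pa_\zeta,
$$
where $\Gamma$ is a real cubic polynomial in $\zeta$. A system
\begin{equation}\label{2.1}
GU=\mathbf AU+\mathbf Bf(x)
\end{equation}
with polynomial $\mathbf A,\mathbf B$ becomes
\begin{equation}\label{2.2}
XU=AU+F,\qquad A=A'+wA''.
\end{equation}
The matrices $A',A''$ are polynomials in $\zeta$ divided by a power of $w^2$, and $F=w\mathbf Bf$ is holomorphic in $\zeta$. By a {\it solution} on an open subset of $\bigcup_xQ_x$ we mean a smooth function that is holomorphic on the fibres and satisfies \eqref{2.1}.

\subsection{A geodesic touching a set at one point}

Geodesics tangent to the support are the usual starting point of support theorems, see \cite{KS}. We need the point of contact to be unique.

\begin{lemma}\label{L:touch}
Let $M$ be admissible and let $S\subset M$ be compact with nonempty interior. There are a point $x_0\in S$, and a smooth function $s$ and a unit vector field $v(x)$ near $x_0$ in $M_1$, such that:

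{\rm(a)} $s(x_0)=0$, $ds\neq0$ and $\la ds,v\ra=0$;

{\rm(b)} the geodesic with initial vector $v(x_0)$ meets $S$ only at time zero;

{\rm(c)} the geodesic with initial vector $v(x)$ misses $S$ if $s(x)<0$.
\end{lemma}

\begin{proof}
If $\rho$ is strictly convex, let $x_0$ maximize $\rho$ on $S$. A critical point of $\rho$ is its strict global minimum, so $d\rho(x_0)\ne0$. Take $s=\rho(x_0)-\rho$ and any $v$ tangent to the level sets.

Let $M$ be simple. Consider the open set of pairs $(o,e)$, $0\ne e\in T_oM_1$, whose geodesic $o(a)$ misses $M$. Put $\rho(x,a)=\operatorname{dist}(x,o(a))$ and
$$
\Psi(x;o,e)=-\rho_a(x,0)=g(\vartheta(x),e),
$$
where $\vartheta(x)\in S_oM_1$ points towards $x$. The map $\vartheta$ is a submersion, and $\vartheta(x)$ is not parallel to $e$ for $x\in M$. Hence $d_x\Psi\ne0$ on $M$. Differentiating $|d_x\rho|^2=1$ twice in $a$, as in \cite[Lemma 3.2]{Yi}, we get
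$$
g(d_x\rho,d_x\rho_{aa})=-|d_x\Psi|^2<0\qquad(a=0).
$$
So $\rho_{aa}$ strictly decreases in $M$ along geodesics from $o$.

The function $\min_{x\in S}\Psi(x;o,e)$ is locally Lipschitz. Choose $(o,e)$ where it is differentiable. All minimizers $x$ then have the same differential of $\Psi$ in $(o,e)$. Thus they have the same $\vartheta$ and the same $\rho_{aa}$, and the minimizer $x_0$ is unique. Take $s=\Psi-\Psi(x_0)$ and $v=\nabla_x\rho(x,0)$. Since $\Psi$ is constant on rays from $o$, properties (a)--(c) follow.
\end{proof}

\section{Uniqueness theorems}

\subsection{The criterion}

Let $k\ge1$, let $A_0,\dots,A_{k-1},B$ be polynomial matrix functions on $SM$, and let $f$ be a smooth vector-valued function on $M$. Along a geodesic consider the system
\begin{equation}\label{3.1}
u^{(k)}=\sum_{j<k}A_j(\gamma,\dot\gamma)u^{(j)}+B(\gamma,\dot\gamma)f(\gamma).
\end{equation}

\begin{theorem}\label{T:crit}
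Let $M$ be admissible. Assume the following condition.

{\rm(C)} For every $x\in M$, every complex covector $\xi\ne0$ at $x$ and every constant vector $c\ne0$, the function $B(x,v)c/\la\xi,v\ra^k$ on $Q_x$ is not holomorphic near any zero of $\la\xi,v\ra$.

Suppose that along every maximal geodesic \eqref{3.1} has a solution with $u=\dots=u^{(k-1)}=0$ at both ends. If $k>1$, suppose also that $f$ vanishes to infinite order on $\pa M$. Then $f=0$.
\end{theorem}

Condition (C) does not involve the $A_j$, whose size and degree are arbitrary. This is what gives global results for nonlinear problems.

\subsection{Polarization tomography}

\begin{theorem}\label{T:pol}
Let $M$ be admissible and let $f_1,f_2$ be smooth fields of endomorphisms of $TM\otimes\C$. If $n=3$, assume that $f_1-f_2$ is symmetric.

{\rm(a)} If $\Phi_{f_1}=\Phi_{f_2}$, then $f_1=f_2$.

{\rm(b)} If $n=3$ and $\Phi_{f_1}(\gamma)$ is proportional to $\Phi_{f_2}(\gamma)$ for every $\gamma$, then $f_1-f_2$ is a scalar function times the identity.
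\end{theorem}

\begin{proof}
(a) Replacing $\pi_vf$ by $\pi_vf\pi_v$ in \eqref{1.1} only adds the solution $\dot\gamma$. In our frame the equation for $f_j$ then reads $\dot\eta=\mathcal A_j(\gamma,\dot\gamma)\eta$, with polynomial $\mathcal A_j$. Let $\Phi_j(t)$ be its fundamental matrix, $\Phi_j(0)=\mathrm{Id}$. We use the standard pseudolinearization: the matrix $u=\Phi_1\Phi_2^{-1}-\mathrm{Id}$ vanishes at both ends and satisfies
\begin{equation}\label{3.2}
\dot u=\mathcal A_1u-u\mathcal A_2+\pi_{\dot\gamma}f\pi_{\dot\gamma},\qquad f=f_1-f_2 .
\end{equation}
It remains to check (C) for $k=1$ and $Bc=\pi_vc\pi_v$.

The projection $\pi_v$ is a rational function of $v$, homogeneous of degree zero. If (C) fails, then $\pi_vc\pi_v=0$ for all non-null $v\in\ker\xi$. Such vectors exist since $n\ge3$; fix one. If $n\ge4$, choose $e,e'\in v^\perp$ with $e,e',\xi^\sharp$ linearly independent. Every nearby pair $(e,e')$ is orthogonal to a nearby vector of $\ker\xi$. So $g(ce,e')=0$ on an open set of pairs, and $c=0$. If $n=3$, the same argument with a single vector $e$ gives $g(ce,e)\equiv0$, and a symmetric $c$ vanishes.

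(b) Replace $\pi_vf\pi_v$ by $P_vf=\pi_vf\pi_v-\frac12\tr(\pi_vf\pi_v)\pi_v$. This multiplies the propagators by scalars and makes their determinants equal. Hence they now agree up to sign. The set of geodesics is connected and contains arbitrarily short ones, so the sign is $+$. We obtain \eqref{3.2} with the source $P_vf$, in which $f$ may be replaced by its trace-free part.

Let $c$ be symmetric and trace-free, with $P_vc=0$ for all non-null $v\in\ker\xi$. If $e$ is null and $\la\xi,e\ra\ne0$, then a nonzero $v\in e^\perp\cap\ker\xi$ is non-null. Hence $g(ce,e)=0$. So the quadratic form of $c$ vanishes on the null cone, and $c=0$.
\end{proof}

\begin{corollary}\label{C:stab}
Let $M$ be simple, $n\ge3$, let $K$ be a compact subset of its interior, and let $\mathcal B$ be a set of fields bounded in $C^\infty$. There is $C$ such that
$$
\|f_1-f_2\|_{L^2(M)}\le C\|\Phi_{f_1}-\Phi_{f_2}\|_{H^1}
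$$
whenever $f_1,f_2\in\mathcal B$ and $f_1-f_2$ is supported in $K$, and is symmetric if $n=3$. The last norm is taken on the manifold of incoming unit vectors.
\end{corollary}

\begin{proof}
Fix $f_1,f_2$, solve \eqref{3.2} with an arbitrary $f$ (symmetric if $n=3$) and $u(0)=0$, and put $Jf=u(\ell)\Phi_2(\ell)$. Then $J(f_1-f_2)=\Phi_{f_1}-\Phi_{f_2}$. The operator $J$ is a ray transform with a smooth weight $WB$, where $W$ is invertible. By \cite{FSU}, applied to the matrix entries, $J^*J$ is a pseudodifferential operator of order $-1$ in the interior of $M$ and depends continuously on the weight. Its principal symbol is a positive multiple of $\int_{\la\xi,v\ra=0}(WB)^*WB\,dv$, which is positive definite by (C).

So elements of $\ker J$ supported in $K$ are smooth, and they vanish by Theorem \ref{T:crit}. The elliptic estimate and Rellich's lemma give
$$
\|f\|_{L^2}\le C\|J^*Jf\|_{H^1(K')}\le C'\|Jf\|_{H^1},
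$$
where $K'$ is a compact neighbourhood of $K$. The constants are locally uniform in $(f_1,f_2)$, and $\mathcal B$ is precompact in $C^\infty$.
\end{proof}

\subsection{Momentum ray transforms}

\begin{corollary}\label{C:mom}
Let $M$ be admissible and let $a$ be a polynomial function on $SM$. Let $f$ be a smooth symmetric tensor field of rank $m$ that vanishes to infinite order on $\pa M$. If
$$
\int_0^\ell t^j\,e^{-\int_0^ta(\gamma,\dot\gamma)}\la f,\dot\gamma^m\ra\,dt=0\qquad(0\le j\le m)
$$
for all maximal geodesics, then $f=0$.
\end{corollary}

\begin{proof}
The hypothesis says that $(d/dt-a)^{m+1}u=\la f,\dot\gamma^m\ra$ has a solution with zero Cauchy data at both ends. Condition (C) holds with $k=m+1$, because a nonzero form of degree $m$ cannot vanish to order $m+1$ on a hyperplane.
\end{proof}

\section{Analyticity near a tangent direction}

We begin the proof of Theorem \ref{T:crit} by showing that $f$ vanishes to infinite order on $\pa M$ also when $k=1$. Let $\rho\ge0$ define $\pa M$ and suppose $f=\rho^jf_j$ with smooth $f_j$. The hypothesis gives $\int_\gamma\rho^jWBf_j\,dt=0$, where the integrating factor $W$ tends to $\mathrm{Id}$ as $\gamma$ shrinks. Divide by $\int_\gamma\rho^j\,dt$ and let $\gamma$ shrink to a unit vector $v\in T_x\pa M$. We get $B(x,v)f_j(x)=0$ for all such $v$, hence also for nearby complex $v$ with $\la d\rho,v\ra=0$. By (C), $f_j(x)=0$, and we continue by induction.

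Extend $f$ by zero, and the coefficients smoothly, to $M_1$. The column $U=(u,\dot u,\dots,u^{(k-1)})$ is a smooth function on the interior of $SM_1$ and satisfies a system \eqref{2.1}. It vanishes at $(x,v)$ if one of the two half-geodesics from $(x,v)$ misses $S=\supp f$.

Assume $S\ne\emptyset$. Fix $x_0$, $s$, $v(x)$ by Lemma \ref{L:touch}, and put $v_0=v(x_0)$. We will reach a contradiction by showing that $f=0$ near $x_0$. All coordinates are centred at $x_0$. Call $v\in Q_{x_0}$ {\it regular} if near $(x_0,v)$ there is a solution that vanishes for $s<0$.

\begin{theorem}\label{T:an}
The vectors $\pm v_0$ are regular.
\end{theorem}

\begin{proof}
We show that $U$ extends holomorphically to a neighbourhood of $(x_0,\pm v_0)$. The extension vanishes for $s<0$, because $U(x,\cdot)$ then vanishes near $\pm v(x)$. The two signs are treated alike.

Use coordinates $(t,z)$ with $\pa_t=v_0$ at $x_0$, and write $q$ for the real slope, so that $X=\pa_t+q\cdot\pa_z+\Gamma\cdot\pa_q$. Let $y_b(t)$ be the trajectory of $X$ with $(z,q)=b$ at $t=0$. The substitution
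\begin{equation}\label{4.1}
(z,q)\mapsto y_b(t)+\rho\,(z,q)
\end{equation}
preserves the form of $X$. Uniformly in small $b$ and $\rho$, the new $\Gamma$ is a real cubic polynomial in $q$ with coefficients bounded in $C^\infty$, and $A,F$ are bounded and holomorphic for $|q|<5$. Steps 1 and 2 concern the rescaled equation, and their constants are uniform in $b$ and $\rho$.

{\it Step 1: a weighted estimate.} Put $Z_a=\{|t|<T,\ |(z,q)|<a\}$ and
$$
\psi=\frac{t^2}{20T^2}-H|(z,q)|^2,\qquad h=\frac\eps N,\qquad \Lambda=(1-h^2\Delta_q)^{1/2}.
$$
Given $H$, we claim that for small $T$, then small $\eps$, and all large even $N$,
\begin{equation}\label{4.2}
\|\Lambda^Ne^{N\psi}V\|\le C\|\Lambda^Ne^{N\psi}(X-A)V\|,\qquad V\in C_0^\infty(Z_3).
\end{equation}
This is a high order relative of the Pestov identity.

Let $D=-ih\pa$, and let $\xi,\eta$ be dual to $z,q$. A dot denotes the derivative along the Hamiltonian flow of the symbol of $X$. Put $\varphi=\log\la\eta\ra+\psi$, $e=\eta/\la\eta\ra$ and $\omega=\dot\eta/\la\eta\ra$. Since $\dot\eta=-\xi-\Gamma_q^T\eta$, the function $1+|\omega|$ is comparable to $\mu=1+|\xi|/\la\eta\ra$, and $\ddot\eta=O(\mu\la\eta\ra)$. We have
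$$
\dot\varphi=e\cdot\omega+\dot\psi,\qquad
\ddot\varphi=|\omega|^2-2(e\cdot\omega)^2+\ddot\psi+O(1+|\omega|).
$$
Also $\ddot\psi-4\dot\psi^2\ge(50T^2)^{-1}-C(1+H^2)$. Hence, for small $T$,
\begin{equation}\label{4.3}
\ddot\varphi+4\dot\varphi^2\ge\tfrac12|\omega|^2+\ddot\psi-4\dot\psi^2-C\ge c\mu^2\quad\text{over }Z_4 .
\end{equation}

Let $\mathcal S_j$ be the class of operators $\sum_{|\alpha|\le j}a_\alpha(t,z,q,D_q)D_z^\alpha$, where $a_\alpha$ is a standard symbol of order $-|\alpha|$ in $\eta$. The classes $\mathcal S_1\mathcal S_1$, $h^{-1}[\mathcal S_1,\mathcal S_1]$ and $[X,\mathcal S_1]$ are contained in $\mathcal S_2$. The coefficients of $X$ and the function $X\psi$ are polynomial in $q$, and
$$
\Lambda^Nq\Lambda^{-N}=q-i\eps D_q\Lambda^{-2}.
$$
Therefore, over $Z_4$,
$$
-ih\Lambda^Ne^{N\psi}Xe^{-N\psi}\Lambda^{-N}=P+i\eps P'+\tfrac{ih}2\operatorname{div}X,
$$
$$
P=-ih\big(X+\tfrac12\operatorname{div}X\big)+\eps P''.
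$$
Here $P',P''\in\mathcal S_1$ are symmetric, with symbols $\dot\varphi+O(\eps)$ and $O(\eps)$ in that class. The function $W=\Lambda^Ne^{N\psi}V$ is supported in $Z_3$, so the coefficients may be cut off outside $Z_4$. For $N\ge4$,
$$
\|(P+i\eps P')W\|^2\ge\eps h\big((4P'^2+ih^{-1}[P,P'])W,W\big).
$$
The operator on the right lies in $\mathcal S_2$ and has the symbol $4\dot\varphi^2+\ddot\varphi+O(\eps\mu^2)$. By \eqref{4.3} and G\aa rding's inequality for the order function $\mu^2$ \cite[Chapter 4]{Zw}, the right side is at least $c\eps h\|W\|^2$. Thus $\|\Lambda^Ne^{N\psi}XV\|\ge c\sqrt N\|W\|$.

Finally, $\|\Lambda^NV\|=\|(1,h\nabla_q)^{\otimes N}V\|$. The Leibniz rule and Cauchy's inequalities give
$$
\|\Lambda^N(AV)\|\le C\sum_j\binom Nj(Ch)^jj!\,\|\Lambda^{N-j}V\|\le C'\|\Lambda^NV\|
$$
for small $\eps$. So $A$ can be absorbed, and \eqref{4.2} follows.

{\it Step 2: localization.} Put $\|V\|_a=\max_{|\alpha|\le N}\|D_q^\alpha V\|_{L^2(Z_a)}$. By Lemma \ref{L:touch}(b), there is $\rho_0>0$ such that $U=0$ on $y_b(t)$ for $|b|\le\rho_0$ and $T/2\le|t|\le T$. We may assume that $b\mapsto y_b(t)$ distorts distances by a factor at most 2 for $|t|\le T$. Use \eqref{4.1} with $|b|<\rho_0$ and $\rho=\rho_b=(\rho_0-|b|)/20$.

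Choose $\chi_N(z,q)$ equal to 1 on $Z_2$ and supported in $|(z,q)|<3$, with $|\pa^\alpha\chi_N|\le(CN)^{|\alpha|}$ for $|\alpha|\le N+1$ \cite[Theorem 1.4.2]{H}. For small $\eps$ and $|\alpha|\le N$ we have
$$
|D_q^\alpha\chi_N|\le1,\quad|D_q^\alpha X\chi_N|\le CN,\quad|D_q^\alpha F|\le C,\quad|D_q^\alpha e^{\pm N\psi}|\le e^{N(1\pm\psi)}.
$$
The last two are Cauchy's inequalities on polydiscs of radius $\eps$. Moreover $\psi\ge-H$ on $Z_1$, and $\psi\le1-4H$ outside $Z_2$. So \eqref{4.2} for $V=\chi_NU$ and the Leibniz rule give, for large $N$,
\begin{equation}\label{4.4}
\|U\|_1\le(C_0e^H)^N+(C_0e^{-3H})^N\|U\|_3,
\end{equation}
where $C_0$ depends only on $n$.

{\it Step 3: absorption.} We argue as in \cite{Si}. In the original coordinates, let $\mathcal T_b$ be the tube of radius $\rho_b$ about $y_b$, $|t|<T$, and put
$$
\mathcal M=\sup_{|b|<\rho_0}\ \max_{|\alpha|\le N}\ \rho_b^{|\alpha|}\|D_q^\alpha U\|_{L^2(\mathcal T_b)}<\infty .
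$$
The tube of radius $3\rho_b$ is covered by a bounded number of tubes $\mathcal T_{b'}$ with $\rho_{b'}\ge\rho_b/2$. By \eqref{4.4},
$$
\mathcal M\le(C_0e^H)^N+C(2C_0e^{-3H})^N\mathcal M .
$$
We fix $H$ at the outset so that $2C_0e^{-3H}<1$. Then $\mathcal M\le2(C_0e^H)^N$ for large even $N$. Hence $\|\pa_q^\alpha U\|_{L^2}\le C^{|\alpha|+1}\alpha!$ near the origin, and $U$ is analytic in $q$ with values in $L^2_x$.

Expand $U$ in Chebyshev polynomials of $q$ on a small cube. The coefficients decay exponentially in $L^2_x$ and are bounded in every $C^j_x$. By interpolation they decay in every $C^j_x$ at half the rate. So the holomorphic extension is smooth in $x$.
\end{proof}

\section{Extension across a hypersurface}

From now on the function $s$ is the first coordinate, and we use \eqref{2.2}.

\subsection{Operators $E$ and $K$}

Write $\zeta=\alpha+i\beta$. Let $\mathcal V$ be the bundle spanned by $X$ and the $\pa_{\bar\zeta_j}$. It has the sections
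$$
E=X+\Gamma(x,\alpha)\cdot\pa_{\bar\zeta},\qquad K=-2i\beta\cdot\pa_{\bar\zeta}.
$$
Call a vector field {\it vertical} if it annihilates $x$. Direct computation shows that $[E,\bar E]$ and $[K,\bar E]-\bar E+E$ are vertical, and that $[K,\bar K]=\bar K-K$. So for $L=E+\kappa K$, with a constant $\kappa\in\C$,
\begin{equation}\label{5.1}
[L,\bar L]=Y-\bar Y,\qquad Y=-2(\Re\kappa)E-|\kappa|^2K+Y_1,
\end{equation}
where $Y_1$ is a combination of the $\pa_{\bar\zeta_j}$, affine in $(\kappa,\bar\kappa)$. Define the real operator
$$
\Delta_L=L\bar L+\bar Y=\bar LL+Y .
$$

The value of $\Delta_L\omega$ at a point depends only on the value of $L$ there. Indeed, let $L'=L+\sum g_jL_j$, with $L_j\in\mathcal V$ and $g_j=0$ at the point, and put $Y'=Y-\sum(\bar Lg_j)L_j$. At that point,
\begin{equation}\label{5.2}
[L',\bar L']=Y'-\bar Y',\qquad L'\bar L'\omega+\bar Y'\omega=\Delta_L\omega .
\end{equation}

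Let $U$ be a solution. Where $|U|>|F|+|\nabla F|$, we have
\begin{equation}\label{5.3}
\Delta_L\log|U|^2\ge-C\big(1+|\kappa|+\big|L\log|U|^2\big|\big).
\end{equation}
To see this, note that $LU=AU+F=O(|U|)$ and $\Delta_LU=A\bar LU+O((1+|\kappa|)|U|)$. Put $\tau=|\bar LU|/|U|$ and $\mu=|L\log|U|^2|$. The left side of \eqref{5.3} is at least $\tau^2-C\tau-C(1+|\kappa|)-\mu^2$, and $\tau\ge\mu-C$.

\begin{lemma}\label{L:max}
Let $\mathcal C\subset\C^d$ be compact, and let $U$ be a solution near $\{0\}\times\mathcal C$ that vanishes for $s<0$. Put $\psi=-s+Hs^2-|x|^2$. If $H$ is large and then $\rho$ is small, there are $C,c>0$ such that, for $\lambda\ge1$,
$$
\sup_{|x|\le\rho,\ \zeta\in\mathcal C}e^{\lambda\psi}|U|\le C\sup_{|x|\le\rho}e^{\lambda\psi}(|f|+|\nabla f|)+Ce^{-c\lambda}.
$$
\end{lemma}

\begin{proof}
Let $H\rho\le1$, so that $\psi\le-|x|^2$ where $U\ne0$. For $\zeta_0\in\mathcal C$ put $\Psi=\psi-|\zeta-\zeta_0|^2$, and maximize $e^{\lambda\Psi}|U|$ over $|x|,|\zeta-\zeta_0|\le\rho$. On the boundary this function is $O(e^{-\lambda\rho^2})$. At an interior maximum with $|U|>|F|+|\nabla F|$, inequality \eqref{5.3} would give
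$$
0\ge\Delta_E(\log|U|^2+2\lambda\Psi)\ge\lambda(4H-C),
$$
with $C$ independent of $H$. This is impossible for large $H$.
\end{proof}

Apply the lemma to the difference of two solutions. It shows that the germ of the solution at a regular $v$ with $\la ds,v\ra\ne0$ is unique. These germs therefore glue near every compact set of such vectors.

\subsection{The extension lemma}

\begin{lemma}\label{L:ext}
Let $\omega$ be a smooth real function that vanishes at a point $(x_1,\zeta_1)$, and let $L=E+\kappa K$. Suppose that at this point
\begin{equation}\label{5.4}
K\omega\ne0,\qquad L\omega=0,\qquad\Delta_L\omega>0 .
\end{equation}
Then every solution defined near the point on $\{\omega>0\}$ extends to a neighbourhood of the point.
\end{lemma}

\begin{proof}
Take $x_1=0$. Note that $\beta_1=\Im\zeta_1\ne0$. Passing to the pair $(U,wU)$, we may assume that $A$ is rational in $\zeta$.

{\it Step 1: coordinates.} The vectors $\Re L$, $\Im L$ lie in $\ker d\omega$ and have independent $x$-components. The restriction of $d\omega$ to the fibre is nonzero. So there is an affine change $\zeta=\zeta_1+C'x+C''q$, with $C''\in GL(d,\C)$, after which
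$$
d\omega=d\Im q_1,\qquad L=a_0\cdot\pa_x,\qquad a_0=(1,\zeta_1),
$$
at the origin. Adding to $\zeta$ a real quadratic form in $(x,q)$ times $iC''e_1$, we arrange that
$$
\omega=\eps_0(|x|^2+|q|^2)+O(|x|^3+|q|^3)\quad\text{for real }q,
$$
with $\eps_0>0$ as small as we wish. Multiply the equation by a scalar polynomial in $q$, equal to 1 at the origin, to clear denominators. For real $q$ it becomes
\begin{equation}\label{5.5}
L'U=\tilde AU+\tilde F,\qquad L'=a(x,q)\cdot\pa_x+b(x,q)\cdot\pa_{\Re q}.
\end{equation}
Here $a,b,\tilde A$ are polynomial in $q$, the source is holomorphic in $q$, $L'$ is a section of $\mathcal V$, and $L'=L$ at the origin.

The bracket $[L',\bar L']$ has no $\pa_{\Im q}$ component. Hence, at the origin, $Y'=\kappa'L-2i\upsilon\cdot\pa_{\bar q}$ with $\upsilon\in\R^d$. By \eqref{5.2},
$$
[L',\bar L']=\kappa'L-\bar\kappa'\bar L-2i\upsilon\cdot\pa_{\Re q},\qquad
\Delta_L\omega=2\eps_0|a_0|^2+\upsilon_1 .
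$$
So $\upsilon_1>0$ if $\eps_0$ is small. Let $\sfp=a\cdot\xi+b\cdot\eta$. At $x=q=0$, $\eta=e_1$, and for all $\xi=(\xi_s,\xi_z)\in\R^n$,
\begin{equation}\label{5.6}
\begin{gathered}
\sfp=a_0\cdot\xi,\qquad\{\Re\sfp,\Im\sfp\}=\upsilon_1-\Im(\kappa'\sfp),\\
\sfp_q=C''^T\xi_z+O(1+|\sfp|).
\end{gathered}
\end{equation}
If $\xi\ne0$ and $a_0\cdot\xi=0$, then $C''^T\xi_z$ is not a multiple of $e_1$. Otherwise $\xi_z\cdot\beta_1=0$ would force $q_1$ to be constant along the line $\C\beta_1$, contrary to $K\omega\ne0$. Write $q=(q_1,q')$ and $\eta=(\eta_1,\eta')$. It follows that, for large $H_1$,
\begin{equation}\label{5.7}
H_1|\sfp_{q'}|^2-|\sfp_{q_1}|^2\ge|\xi|^2-C(1+|\sfp|^2).
\end{equation}

{\it Step 2: the FBI transform.} For small $\nu>0$ put $V(x,q)=\chi(q)U(x,q+i\nu e_1)$, where $\chi\in C_0^\infty(\R^d)$ is a fixed cutoff equal to 1 near $0$. This function is smooth. All neighbourhoods and exponential rates below are independent of $\nu$; the constants in front of exponentials need not be. Define
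$$
\mathcal TV(x,p,\eta)=\int e^{i(p-q)\cdot\eta/h-(p-q)^2/2h}\,V(x,q)\,dq .
$$
Let $1/2\le|\eta|\le2$, and write $e_1-\eta/|\eta|=\delta e$ with $|e|=1$ and $\delta>0$. Then $e\cdot e_1=\delta/2$ and $e\cdot\eta\le-\delta/4$. Deform the contour by $q\mapsto q+i\tau e$, where $\tau=(c_1\delta-|q-p|)_+$. For real $q$,
$$
\omega(x,q+i\tau e)\ge\tau\big(\delta/2-C(|x|+|q|+\tau)\big).
$$
So the deformation is allowed if $c_1$ is small and $|x|+|p|\le c_1\delta$. On the new contour the real part of the phase is at most $-\tau\delta/8-|q-p|^2/2$. Thus
\begin{equation}\label{5.8}
\mathcal TV=O(e^{-c_2\delta^2/h})\quad\text{for }|x|+|p|\le c_1\delta,
\end{equation}
and $\mathcal TV=O(1)$ everywhere. Derivatives satisfy the same bounds up to powers of $1/h$. We next prove exponential decay near the remaining point $y_*=(0,0,e_1)$ of the space of $y=(x,p,\eta)$.

{\it Step 3: a weighted estimate.} With $D=-ih\pa$, the transform turns $q$ into $p-D_\eta$ and $D_q$ into $D_p$. It is annihilated by $Z=D_p-\eta-iD_\eta$. So \eqref{5.5} gives, near $y_*$,
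$$
Z\,\mathcal TV=0,\qquad R\,\mathcal TV=O(e^{-c/h}).
$$
The error comes from the holomorphic source and from derivatives of $\chi$. Here $R$ is a semiclassical differential operator. Its principal symbol is the scalar $\sfp(x,p-\eta^*+i\nu e_1,\xi,p^*)$, where $p^*,\eta^*$ are dual to $p,\eta$.

Take the weight
$$
\varphi=\eps\big(H_1|\eta'|^2-(\eta_1-1)^2-H_2|x|^2-H_2|p|^2\big),
$$
with $H_2$ large and then $\eps$ small. By \eqref{5.8}, $e^{\varphi/h}\mathcal TV$ and its derivatives decay exponentially on compact subsets of a punctured neighbourhood of $y_*$.

Let $R_\varphi=e^{\varphi/h}Re^{-\varphi/h}$, with principal symbol $r$, and define $Z_\varphi$ in the same way. At $y_*$ we have $d\varphi=0$, and the symbol of $Z_\varphi$ vanishes only for $p^*=e_1$, $\eta^*=0$. There, for $\nu=0$,
$$
\{\Re r,\Im r\}=\{\Re\sfp,\Im\sfp\}+2\eps\big(H_1|\sfp_{q'}|^2-|\sfp_{q_1}|^2-H_2|a_0|^2\big).
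$$
For small $\eps$, \eqref{5.6} and \eqref{5.7} give
$$
\{\Re r,\Im r\}+C|r|^2\ge c\la\xi\ra^2 .
$$
The left side is a quadratic polynomial in $\xi$. So the inequality persists for nearby $y,p^*,\eta^*$ and small $\nu$.

Let $N$ be the order of $R$. For large $C_1$, the differential operator
$$
\frac1{2h}[R_\varphi^*,R_\varphi]+CR_\varphi^*R_\varphi+C_1\sum_{|I|\le1,\ 1\le|J|\le N}(D_x^IZ_\varphi^J)^*D_x^IZ_\varphi^J
$$
has principal symbol at least $c\la\xi\ra^2\la(p^*,\eta^*)\ra^{2N}$ over a neighbourhood of $y_*$. Its full symbol belongs to the class of this order function. By G\aa rding's inequality, for $W$ supported near $y_*$ and small $h$,
$$
\|W\|^2\le Ch^{-1}\|R_\varphi W\|^2+C\sum_{I,J}\|D_x^IZ_\varphi^JW\|^2 .
$$
Apply this to $W=\chi_1e^{\varphi/h}\mathcal TV$, where $\chi_1$ has small support and equals 1 near $y_*$. The right side is exponentially small. Since $\varphi(y_*)=0$, the function $\mathcal TV$ is exponentially small in $L^2$ near $y_*$. By interpolation, all its derivatives decay uniformly at half the rate.

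{\it Step 4: inversion.} By Step 3 and \eqref{5.8}, $\mathcal TV$ and its derivatives are $O(e^{-c/h})$ whenever $|x|$, $|p|$ and $||\eta|-1|$ are less than $c$. We use the inversion formula \cite[Section 9.6]{H}
$$
V(x,p)=(2\pi)^{-d}\int_{\R^d}\big(1+\tfrac i2\eta\cdot D_\eta\big)\mathcal TV(x,p,\eta)\Big|_{\eta=\vartheta/|\vartheta|,\ h=1/|\vartheta|}\,d\vartheta
$$
and the identity
$$
\mathcal TV(x,p+ip',\eta)=e^{(|p'|^2/2-p'\cdot\eta)/h}\,\mathcal TV(x,p,\eta-p').
$$
They show that $V$ extends, smoothly in $x$ and holomorphically in $q$, to $|x|,|q|<c'$. The number $c'$ is independent of $\nu$. Taking $\nu\ll c'$ proves the lemma.
\end{proof}

\section{Continuation along complex great circles}

\begin{theorem}\label{T:circle}
Let $P\subset T_{x_0}M$ be a real plane that contains $v_0$ and on which $ds\ne0$. Then every vector of $Q_{x_0}\cap(P\otimes\C)$ is regular.
\end{theorem}

Choose $z$ so that, at $x_0$, $\pa_{z_1}=v_0$ and $\pa_s\in P$. Write $\zeta=(\sigma,\theta)\in\C\times\C^{n-2}$. Apart from $\pm v_0$, the vectors in the theorem have slopes $(\sigma,0)$. Once a branch of $w$ is chosen, we call $\sigma$ regular if this vector is regular.

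\begin{lemma}\label{L:rect}
Let $\Pi\subset\C$ be a closed rectangle on which $w\ne0$, and fix a branch of $w$ on it.

{\rm(a)} Suppose that $\Pi$ does not meet $\R$ and that one side consists of regular points. Then the points inside $\Pi$ on the midline perpendicular to that side are regular.

{\rm(b)} Suppose that $\Pi=\{|\Re\sigma|\le R,\ |\Im\sigma|\le r_0\}$ and that $\pa\Pi$ consists of regular points. Then all points of $\Pi$ are regular.
\end{lemma}

\begin{proof}
The function $\overline{U(x,\bar\zeta)}$ satisfies an equation of the same type as $U$. So it is enough to continue $U$ into the region $r:=\Im\sigma>0$. There we write $\theta=\theta_0+\sigma\theta_1$ with real $\theta_0,\theta_1$, and use $(x,\theta_0,\theta_1,\sigma)$ as coordinates. Solutions are holomorphic in $\sigma$, and $K=-2ir\pa_{\bar\sigma}$. Put
$$
\varsigma=s+|z|^2+|\theta_0|^2+|\theta_1|^2 .
$$

{\it Step 1: the operator $\Delta_L$.} Let $\mathcal A$ be the ring of functions of $(x,\alpha,r,\theta_1)$ that are smooth up to $r=0$. Let $\mathcal E$ be the $\mathcal A$-module generated by the fields $r\pa_z,r\pa_\alpha,r\pa_\beta$ of the original coordinates. It contains $K$ and $E-X_0$, where $X_0=\pa_s+\alpha\cdot\pa_z+\Gamma(x,\alpha)\cdot\pa_\alpha$. It is closed under brackets with itself and with $X_0$. Its elements annihilate $s$, and map $\mathcal A$ and $\log r$ into $\mathcal A$. In particular $[K,\bar E]$ and $Y_1$ belong to $\mathcal E$.

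We have $K\log r=1$ and $K\varsigma=0$. So \eqref{5.1} gives, where $s\ge0$ and $\varsigma=O(\delta)$, uniformly as $r\to0$,
\begin{equation}\label{6.1}
\begin{aligned}
L\log r&=\kappa+O(1),&\Delta_L\log r&=-|\kappa|^2+O(1+|\kappa|),\\
L\varsigma&=1+O(\sqrt\delta),&\Delta_L\varsigma&=-2\Re\kappa+O(1+\sqrt\delta\,|\kappa|).
\end{aligned}
\end{equation}
For a smooth real function $\phi(\sigma)$ it gives
\begin{equation}\label{6.2}
L\phi=\kappa K\phi+O(1),\quad|K\phi|=r|\nabla\phi|,\quad\Delta_L\phi=|\kappa|^2r^2\Delta\phi+O(1+|\kappa|).
\end{equation}

{\it Step 2: barriers.} In case (a), choose Cartesian coordinates in which $\Pi=\{|\sigma_1|\le a_1,\ 0\le\sigma_2\le a_2\}$ and the regular side is $\sigma_2=a_2$. Let $(0,2a_3)$, $a_3>0$, be the point to be reached. Put
$$
\omega=\delta\phi-\varsigma,\qquad\phi=\exp\big(H(\sigma_2-a_3-a_2\sigma_1^2/a_1^2)\big)-1 .
$$
Then $\phi<0$ on the other three sides, and $r\Delta\phi>3|\nabla\phi|>0$ on $\Pi$ for large $H$. Consider a point with $s\ge0$, $\sigma\in\Pi$ and $\omega>0$, and choose $\kappa$ so that $L\omega=0$ there. As $\delta\to0$, \eqref{6.1} and \eqref{6.2} give $\delta r|\kappa||\nabla\phi|=1+o(1)$ and
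$$
\Delta_L\omega\ge|\kappa|\big(r\Delta\phi/|\nabla\phi|-2-o(1)\big)>0 .
$$

In case (b), put $\sigma_1=\Re\sigma$, $\sigma_2=r$, and $\omega=r(\delta-\varsigma)_+^2$. At a point with $s\ge0$ and $\omega>0$, the equation $L\omega=0$ gives $\kappa=(2+O(\sqrt\delta))/(\delta-\varsigma)$. By \eqref{6.1},
\begin{equation}\label{6.3}
\Delta_L\log\omega=\frac{-4+8-2+O(\sqrt\delta)}{(\delta-\varsigma)^2}\ge\frac1{(\delta-\varsigma)^2}.
\end{equation}
In both cases \eqref{5.4} holds at these points for small $\delta$, and $\pa\omega/\pa\sigma_2>0$.

{\it Step 3: sweeping.} Let $\mathcal W$ be the set where $r>0$, $\omega>0$, and $|x|$, $|\theta_0|$, $|\theta_1|$, $\operatorname{dist}(\sigma,\Pi)$ are less than $\eps$. Put $\mathcal K=\mathcal W\cap\{s\ge0,\ \sigma\in\Pi\}$. We take $\eps$ small and then $\delta$ small. The regular points, and the value zero for $s<0$, provide a solution on $\mathcal W\setminus\mathcal K$. The set $\mathcal K_\mu=\mathcal K\cap\{\omega\ge\mu\}$ is compact for $\mu>0$ and empty for large $\mu$.

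Let $\mu_0$ be the infimum of those $\mu>0$ for which the solution extends to $\mathcal W\cap\{\omega>\mu\}$. The extensions are unique, by analytic continuation in $\sigma$. Suppose $\mu_0>0$. By Lemma \ref{L:ext}, the solution on $\{\omega>\mu_0\}$ extends to a box about each point of $\mathcal K\cap\{\omega=\mu_0\}$. We take these boxes in the coordinates $(x,\theta_0,\theta_1,\sigma_1,\omega)$.

From a point in two boxes, or in a box and outside $\mathcal K$, one reaches $\{\omega>\mu_0\}$ within the same set by increasing $\sigma_2$. So the extensions agree with one another and with the given solution. By compactness $\mu_0$ can be decreased, a contradiction. Thus the solution extends to $\mathcal W$. This proves (a).

{\it Step 4: crossing the real axis.} In case (b), maximize $\omega|U|^2$ over $\mathcal K_\mu$. Suppose the maximum is at a point with $\sigma\notin\pa\Pi$ and $|U|>|F|+|\nabla F|$. Then $s>0$ there. For some $N\ge1$, the function $\log|U|^2+N\log\omega$ is critical at this point, and has a maximum there on the level set of $\omega$. Choose $L$ with $L\omega=0$; then also $L|U|^2=0$. By \eqref{5.3} and \eqref{6.3},
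$$
0\ge-C(\delta-\varsigma)^{-1}+(\delta-\varsigma)^{-2},
$$
which is false for small $\delta$. Hence $\omega|U|^2$ is bounded independently of $\mu$. In particular $|U|\le C|\Im\sigma|^{-1/2}$ for small $x$ and small real $\theta$, on both sides of the real axis.

So $U$ has boundary values $U_\pm$, which are distributions in the real variables $(x,\sigma,\theta)$. They satisfy \eqref{2.2} and vanish for $s<0$. For real slopes, $X$ is a real vector field with $Xs=1$. Integrating along its trajectories, we see that $U_+=U_-$ near $\{x=0,\ \theta=0,\ |\sigma|\le R\}$. Pairing with test functions of $(x,\theta)$ and using the edge-of-the-wedge theorem in one variable, we get
$$
\oint_{\pa\Pi}\sigma^jU(x,\sigma,\theta)\,d\sigma=0\qquad(j\ge0)
$$
for small $x$ and small real $\theta$. By the identity theorem the same holds for complex $\theta$. The Cauchy integral over $\pa\Pi$ now extends $U$ to all of $\Pi$.
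\end{proof}

\begin{proof}[Proof of Theorem \ref{T:circle}]
The quadratic polynomial $w^2(0,\sigma,0)$ has two non-real zeros. By Theorem \ref{T:an}, all large $\sigma$ are regular for both branches of $w$. Every non-real $\sigma$ with $w\ne0$ is joined to infinity by a ray that avoids $\R$ and these zeros. So it is regular by Lemma \ref{L:rect}(a). Real $\sigma$ are then regular by Lemma \ref{L:rect}(b), with $R$ large and $r_0$ small.
\end{proof}

\begin{corollary}\label{C:hyp}
For every complex covector $\xi$ at $x_0$ there is a regular $v$ with $\la\xi,v\ra=0$, such that either $v=v_0$ or $\la ds,v\ra\ne0$.
\end{corollary}

\begin{proof}
We may assume $\la\xi,v_0\ra=1$. For real $e\perp v_0$, the vector $e-\la\xi,e\ra v_0$ lies in $\ker\xi$ and has square $|e|^2+\la\xi,e\ra^2$. Since $n\ge3$, this is not identically zero in $e$. Choose $e$ for which it is nonzero and $\la ds,e\ra\ne0$, and normalize.
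\end{proof}

\section{End of the proof of the criterion}

Fix coordinates $(s,z)$ with $\pa_{z_1}=v_0$ at $x_0$. Near $v_0$ we use slopes with respect to $z_1$, and elsewhere slopes with respect to $s$. In both cases $\hat\zeta$ denotes the vector with slope $\zeta$ whose distinguished component is 1.

By Corollary \ref{C:hyp} and the compactness of projective space, there are finitely many polydiscs of slopes, centred at regular vectors, with two properties. First, near the closure of each there is a solution $U$ that vanishes for $s<0$. Second, every $\la\xi,\hat\zeta\ra$ has a zero in one of the concentric polydiscs of half the size. Let $\mathcal D_\tau$ be the disjoint union of these polydiscs, shrunk by the factor $\tau\le1$.

On $\mathcal D_1$, the first block $u$ of $U$ satisfies
\begin{equation}\label{7.1}
(\hat\zeta\cdot\pa_x)^ku-\tilde B(x,\zeta)f=\mathcal Ru,\qquad\tilde B=w^kB .
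\end{equation}
Here $\mathcal R$ is a differential operator in $(x,\zeta)$ of order at most $k-1$ in $x$, with coefficients holomorphic in $\zeta$.

We have $\la ds,\hat\zeta\ra\ne0$ on the distinguished boundaries of the polydiscs. So Lemma \ref{L:max} and the maximum principle in $\zeta$ give
\begin{equation}\label{7.2}
\begin{gathered}
\sup_{|x|\le2\rho,\ \zeta\in\mathcal D_1}e^{\lambda\psi}|u|\le C\mathcal M(\lambda)+Ce^{-c\lambda},\\
\mathcal M(\lambda)=\sup_{|x|\le\rho}e^{\lambda\psi}(|f|+|\nabla f|).
\end{gathered}
\end{equation}
The region $\rho\le|x|\le2\rho$ is covered by the last term, since $\psi\le-|x|^2$ where $u\ne0$. We take $\rho$ so small that $1/2\le|d\psi|\le2$ for $|x|\le2\rho$. It remains to bound $f$ in terms of $u$, with a gain.

\begin{lemma}\label{L:div}
Let $1/2<\tau'<\tau\le1$. For complex $\xi$ with $|\xi|=1$, constant vectors $c$ and holomorphic $V$,
$$
\|V\|_{L^2(\mathcal D_{\tau'})}+|c|\le C\big\|\la\xi,\hat\zeta\ra^kV-\tilde B(0,\zeta)c\big\|_{L^2(\mathcal D_\tau)} .
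$$
\end{lemma}

\begin{proof}
For $c=0$ this is the usual estimate for division by a polynomial of unit norm. It therefore suffices to bound $|c|$. Suppose that $|c_j|=|\xi_j|=1$ and the right side tends to zero. By the case $c=0$, the $V_j$ are locally bounded in $\mathcal D_\tau$. A subsequence converges to a holomorphic $V$ with $\la\xi,\hat\zeta\ra^kV=\tilde B(0,\zeta)c$ and $c\ne0$. Since $\la\xi,\hat\zeta\ra$ has a zero in $\mathcal D_\tau$, this contradicts (C).
\end{proof}

Fix $x_1$ with $|x_1|\le\rho$ and put $\nu=d\psi(x_1)$. For integers $j$ define
$$
\|V\|_{j,\tau}=\big\|(\lambda^2-\Delta_x)^{j/2}e^{\lambda\nu\cdot(x-x_1)}V\big\|_{L^2(\R^n\times\mathcal D_\tau)},
$$
and omit $\tau$ for functions of $x$ alone. Apply Lemma \ref{L:div} to Fourier transforms, with $\xi$ proportional to $\xi'+i\lambda\nu$, $\xi'\in\R^n$. By Plancherel's theorem, for $V$ and $f'$ compactly supported in $x$,
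\begin{equation}\label{7.3}
\|V\|_{j,\tau'}+\|f'\|_{j-k}\le C\big\|(\hat\zeta\cdot\pa_x)^kV-\tilde B(0,\zeta)f'\big\|_{j-k,\tau}.
\end{equation}
We use this only for $1\le j\le N=2(n+k+2)$ and finitely many $\tau,\tau'$. If $\rho$ is small, $\lambda$ is large and $f'$ is supported in $|x|\le2\rho$, we may therefore replace $\tilde B(0,\zeta)$ by $\tilde B(x,\zeta)$ in \eqref{7.3}.

Fix $1=\tau_0>\dots>\tau_N>1/2$. Let $\chi_0,\dots,\chi_N$ be fixed cutoff functions of $\sqrt\lambda\,(x-x_1)$, equal to 1 near $x_1$, with $\chi_{j-1}=1$ near $\supp\chi_j$. Apply \eqref{7.3} to $\chi_ju$ and $\chi_jf$, and use \eqref{7.1}. Each derivative of $\chi_j$ costs $\sqrt\lambda$, and derivatives in $\zeta$ are bounded by Cauchy's inequalities. We obtain
$$
\|\chi_ju\|_{j,\tau_j}+\|\chi_jf\|_{j-k}\le C\sqrt\lambda\,\|\chi_{j-1}u\|_{j-1,\tau_{j-1}} .
$$
Iterating and using the Sobolev embedding,
$$
|f(x_1)|+|\nabla f(x_1)|\le C\lambda^{n+1+k-N}\|\chi_Nf\|_{N-k}\le C\lambda^{-1}\|\chi_0u\|_{0,1}.
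$$
On $\supp\chi_0$ we have $\lambda\nu\cdot(x-x_1)=\lambda\psi(x)-\lambda\psi(x_1)+O(1)$. Together with \eqref{7.2}, this yields
$$
\mathcal M(\lambda)\le C\lambda^{-1}\mathcal M(\lambda)+Ce^{-c\lambda}.
$$
Thus $\mathcal M(\lambda)=O(e^{-c\lambda})$, and $f=0$ wherever $|x|\le\rho$ and $\psi>-c$. This set is a neighbourhood of $x_0$, contrary to $x_0\in\supp f$. Theorem \ref{T:crit} is proved.

\end{document}
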